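\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\op}{\operatorname}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\holim}{\operatornamewithlimits{holim}}
\newcommand{\HH}{\op{H}}
\newcommand{\CC}{\op{C}^\bullet}
\newcommand{\SL}{\op{SL}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title[Homology below the dimension of the building]{Homology of
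Chevalley groups over function fields:\\ below the dimension of the building}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth affine curve with $s$ punctures over
$k=\overline{\FF}_p$, and let $G$ be a simply connected almost simple group
of rank $r$. For $\ell\neq p$ we compute the mod $\ell$ homology of $G(k[C])$
in all degrees below $rs$, the dimension of the building. As a consequence,
Friedlander's isomorphism conjecture holds for all connected reductive groups
over the algebraic closure of $\FF_p(t)$. For $\SL_2$ over any algebraically
closed field, we also give integral forms of Wendt's results on the parabolic
subcomplex and on the homology above degree $s$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\overline{C}$ be a connected smooth projective curve of genus $g$ over an
algebraically closed field $k$, and let
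$C=\overline{C}\setminus\{P_1,\dots,P_s\}$ with $s\geq1$. The group
$\SL_2(k[C])$ acts on a product $\fX_C$ of $s$ trees. Wendt \cite{wendt}
computed, with $\ZZ[1/2]$-coefficients, the equivariant homology of the
parabolic subcomplex $\fP_C\subset\fX_C$, and deduced the homology of
$\SL_2(k[C])$ with odd finite coefficients in degrees $i>s$. The remaining
degrees involve what he calls the unknown quotient
$\mathfrak{U}_C=\fX_C/\fP_C$. They are the ones that matter for function
fields, where $s$ tends to infinity.

Our main result determines the homology in all degrees $i<s$ when
$k=\overline{\FF}_p$. It holds in any rank and includes the prime $2$. Write
$\cG=\cG_C$ for the ind-algebraic group $R\mapsto G(k[C]\otimes_kR)$. For the
proofs, cf.\ Theorem~\ref{thm:compare} and Proposition~\ref{prop:top}.

\begin{mainthm}\label{thm:main}
Let $k=\overline{\FF}_p$, let $\ell\neq p$ be a prime, and let $G$ be a simply
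connected almost simple Chevalley group of rank $r$.
\begin{enumerate}
\item The restriction map
$$
\HH^i_{\text{\rm\'et}}(B\cG,\ZZ/\ell)\to\HH^i(G(k[C]),\ZZ/\ell)
$$
is bijective for $i<rs$ and injective for $i=rs$.
\item The ring $\HH^\bullet_{\text{\rm\'et}}(B\cG,\ZZ/\ell)$ is isomorphic to
the mod $\ell$ cohomology of the space $\op{Map}(\Theta,BG(\mathbb{C}))$,
where $\Theta$ is a wedge of $2g+s-1$ circles and $G(\mathbb{C})$ has its Lie
group topology.
\end{enumerate}
\end{mainthm}

For $\SL_n$ this is an explicit formula. The tautological bundle on
$C\times B\cG$ has Chern classes, whose K\"unneth components give classes
$c_j$ of degree $2j$ and a copy $X_j$ of
$\HH^1_{\text{\rm\'et}}(C,\ZZ/\ell)^\vee$ in degree $2j-1$.

\begin{corollary}\label{cor:sln}
For $k=\overline{\FF}_p$ and $\ell\neq p$, the map
$$
\ZZ/\ell[c_2,\dots,c_n]\otimes{\textstyle\bigwedge}(X_2\oplus\dots\oplus X_n)
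\to\HH^\bullet(\SL_n(k[C]),\ZZ/\ell)
$$
is bijective in degrees $<(n-1)s$ and injective in degree $(n-1)s$. For the
function field $K=k(C)$ we have, in all degrees,
$$
\HH_\bullet(\SL_n(K),\ZZ/\ell)\cong\HH_\bullet(B\op{SU}(n),\ZZ/\ell)\otimes
\bigotimes_{j=2}^n{\textstyle\bigwedge}\big(K^\times/(K^\times)^\ell\big),
$$
where the $j$-th exterior algebra is generated in degree $2j-1$.
\end{corollary}

Together with \cite{wendt}, this gives
$\HH_i(\SL_2(\overline{\FF}_p[C]),\ZZ/\ell)$ for odd $\ell\ne p$ and every
$i\neq s$. The range is sharp: for $\overline{C}=\mathbb{P}^1$ and $s\geq4$
the group in degree $s$ is infinite, cf.\ Proposition~\ref{prop:sharp}.

Passing to the limit over all curves gives the second result, cf.\
Section~\ref{sec:fm}.

\begin{mainthm}\label{thm:fm}
Let $\Omega$ be an algebraic closure of $\FF_p(t)$, let $G$ be a connected
reductive group over $\Omega$, and let $\ell\neq p$. Then Friedlander's
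isomorphism conjecture holds for $G$: the map
$$
\HH^\bullet_{\text{\rm\'et}}(BG_\Omega,\ZZ/\ell)\to\HH^\bullet(G(\Omega),\ZZ/\ell)
$$
is an isomorphism.
\end{mainthm}

In particular, for $k=\overline{\FF}_p$ the colimit of the homology of the
unknown quotients in \cite[Theorem 2]{wendt} vanishes. The conjecture was
proved over $\overline{\FF}_p$ by Friedlander and Mislin \cite{fm}. Over other
fields it is known for solvable groups, in the stable range by Suslin's
rigidity theorem, and in low degrees, cf.\ \cite[Chapter 5]{knudson}. Morel
\cite{morel} proposed a general approach through $\mathbb{A}^1$-homotopy
theory, which to our knowledge has not been completed. We know of no earlier
proof in all degrees for a non-solvable group over a field other than
$\overline{\FF}_p$.

The third result, which is much more elementary, removes restrictions on the
coefficients from \cite[Theorem 1]{wendt} and its corollary. Recall from
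\cite[Lemma 5.2, Proposition 6.1]{wendt} that $\fP_C$ is a disjoint union of
invariant subcomplexes $\fP_C(\mathcal{L})$, indexed by $\op{Pic}(C)$ modulo
inversion, and that those with $\mathcal{L}^2\not\cong\mathcal{O}$ have
integral equivariant homology $\HH_\bullet(k[C]^\times)$. Let $N\subset\SL_2$
be the monomial subgroup.

\begin{mainthm}\label{thm:par}
Let $k$ be any algebraically closed field, $A=k[C]$ and $\Gamma=\SL_2(A)$.
\begin{enumerate}
\item If $\mathcal{L}^2\cong\mathcal{O}$, there is a long exact sequence of
integral homology groups
$$
\cdots\to\HH_i(N(A))\to\HH_i^\Gamma(\fP_C(\mathcal{L}))\to
\bigoplus_{A^\times/(A^\times)^2}\HH_i(\SL_2(k),N(k))\to\cdots.
$$
The same holds after dividing all groups by $\{\pm1\}$.
\item The map $\HH_i^\Gamma(\fP_C,\ZZ[1/2])\to\HH_i(\Gamma,\ZZ[1/2])$ is
bijective for $i>s$ and injective for $i=s$. For $\Gamma/\{\pm1\}$ this holds
with $\ZZ$-coefficients.
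\end{enumerate}
\end{mainthm}

After inverting $2$, the relative groups in (1) are the refined scissors
congruence groups of \cite[Appendix A]{wendt}. Part (2) says that the
unipotent stabilizers cancel, as they do in Knudson's computation for elliptic
curves, cf.\ \cite[Chapter 4]{knudson}.

Theorem~\ref{thm:main} is a torsion counterpart of Harder's theorem
\cite{harder} that the reduced rational cohomology of $G(\FF_q[C])$ is
concentrated in degree $rs$. The answer is an \'etale model of the kind
considered by Dwyer and Friedlander \cite{df}. For the proof, we view cells of
the quotient of the building as parahoric bundles fixed by Frobenius, and then
allow the isomorphism with the Frobenius pullback to have poles at the
punctures. This gives stacks of Drinfeld shtukas. Once arbitrary poles are
allowed at one puncture, the cohomology is easy to compute in the limit over
$q$. The main work is to show that a stratum of dimension $d$ contributes only
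in degrees $\geq d$. Since the stacks are not proper, this needs a Lefschetz
theorem for graphs of Frobenius, Theorem~\ref{thm:lef}.

The use of Frobenius and Lang's theorem in this subject goes back to Quillen
and to \cite{fm}. The strata and their resolutions are modelled on those of
Deligne and Lusztig \cite{dl}. The idea of bounding torsion cohomology by
applying Artin vanishing to such strata comes from Caraiani and Scholze
\cite{cs}. That high powers of Frobenius behave generically is familiar from
Hrushovski's theorem, cf.\ \cite{var:frob}.

One would like to have Theorem~\ref{thm:main} over every algebraically closed
field, which would give Friedlander's conjecture in general. We do not prove
this. Our argument uses that every $k$-point is fixed by a power of Frobenius.

\subsection{Structure of the paper:}
Section~\ref{sec:prelim} collects facts on loop groups and bundles.
Section~\ref{sec:lef} proves the Lefschetz theorem, and Section~\ref{sec:sht}
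applies it to shtukas. Group cohomology is compared with the cohomology of
$B\cG$ in Section~\ref{sec:compare}, and the latter is computed in
Section~\ref{sec:fm}. Section~\ref{sec:par} treats the degrees $i\geq s$ for
$\SL_2$.

\section{Preliminaries: cochains, loop groups, bundles}\label{sec:prelim}

Until Section~\ref{sec:par} we use the following notation.
\begin{itemize}
\item $k=\overline{\FF}_p$ and $\Lambda=\ZZ/\ell$. Tate twists are
trivialized.
\item $G$ is as in Theorem~\ref{thm:main}, and $\Gamma=G(k[C])=\cG(k)$.
\item $\FF_q$ runs through the finite subfields of $k$ over which the data at
hand are defined, and $F=F_q$ is the $k$-linear Frobenius endomorphism.
\item ``For large $q$'' means for all $\FF_q$ containing some fixed finite
field.
\end{itemize}

\subsection{Recollection on cochains}

For a prestack $\mathcal{X}$, let $\CC(\mathcal{X})$ be the homotopy limit of
$R\Gamma_{\text{\rm\'et}}(V,\Lambda)$ over the finite type schemes
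$V\to\mathcal{X}$, cf.\ \cite[\S2.3]{gl}. This functor satisfies \'etale
descent and turns colimits, always understood as homotopy colimits, into
homotopy limits. For a groupoid, regarded as a constant stack, it computes the
cohomology of the classifying space. For a complex $K$ we write $K\geq m$ if
$\HH^i(K)=0$ for $i<m$. This condition is stable under extensions and homotopy
limits. Descent and the K\"unneth formula give the following.

\begin{lemma}\label{lem:acyclic}
Let $\mathcal{X}'\to\mathcal{X}$ be a map whose base change to any finite type
scheme $V$ is, \'etale locally on $V$, a projection $\Phi\times V\to V$ with
$\CC(\Phi)\simeq\Lambda$. Then $\CC(\mathcal{X})\simeq\CC(\mathcal{X}')$.
\end{lemma}

\subsection{Loop groups and parahoric bundles}

Let $LG$ be the product of the loop groups of $G$ at $P_1,\dots,P_s$, with
standard Iwahori subgroup $I$ and affine Weyl group $W$. The set of simple
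reflections is $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_s$, with
$|\Sigma_i|=r+1$. We write $|w|$ for the length of $w\in W$, and
$\op{supp}w\subset\Sigma$ for its support. A subset $J\subset\Sigma$ is
\emph{spherical} if $W_J$ is finite, i.e., if $J$ contains no $\Sigma_i$. For
every $J\subset\Sigma$ put
$$
\mathcal{P}_J=IW_JI,\qquad\op{Fl}_J=LG/\mathcal{P}_J,\qquad
\cB_J=[\cG\backslash\op{Fl}_J],\qquad\cG_J=\cG\cap\mathcal{P}_J.
$$
If $\Sigma_i\subset J$, the $i$-th factor of $\mathcal{P}_J$ is the whole loop
group. Write $\cB=\cB_\emptyset$, and $\pi_J:\cB\to\cB_J$ for the projection.

The uniformization theorem \cite{ds,heinloth} says that a family of torsors
under a parahoric model of $G$ on $\overline{C}$ is, \'etale locally on the
base, trivial away from any given point of $\overline{C}$. It has two
consequences.

If $J$ is spherical, then $\cB_J$ is the smooth algebraic stack of torsors
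under the parahoric model of type $J$. In particular $\cB$ classifies
$G$-bundles with Borel reductions at the $P_i$, and $\pi_J$ is a bundle with
fibre the flag variety $\mathcal{P}_J/I$.

If $J$ is not spherical, then $\cG\to\op{Fl}_J$ is \'etale locally surjective,
so $\cB_J=B\cG_J$.

\begin{lemma}\label{lem:conn}
If $J$ is not spherical, then $\cG_J$ is connected.
\end{lemma}

\begin{proof}
We follow an argument of Drinfeld, cf.\ \cite[\S5]{ls}. Let $C'\subset C$ be a
dense open subset, and let $Q$ be the product of $\op{Fl}_J$ and the affine
Grassmannians at the points of $C\setminus C'$. By uniformization,
$\cG_{C'}\to Q$ is a $\cG_J$-torsor. The induced $\pi_0(\cG_J)$-torsor is
trivial, since $Q$ is an increasing union of Schubert varieties, each the
image of an iterated $\mathbb{P}^1$-bundle under a proper map with connected
fibres. Hence $\pi_0(\cG_J)\to\pi_0(\cG_{C'})$ is injective. Any
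$\gamma\in\cG_J(k)$ is a product of root elements $u_\alpha(f)$ with
$f\in k(C)$. If all these $f$ are regular on $C'$, scaling them connects
$\gamma$ to $1$ in $\cG_{C'}$.
\end{proof}

\begin{lemma}\label{lem:building}
With $J$ running through the spherical subsets, we have
$$
\CC(B\Gamma)\simeq\holim_J\CC(\cB_J(k)),\qquad
\CC(B\cG)\simeq\holim_J\CC(\cB_J).
$$
\end{lemma}

\begin{proof}
The space $\colim_J\op{Fl}_J(k)$ is the building, which is contractible. This
gives the first statement. For the second, by Lemma~\ref{lem:acyclic} it
suffices that $\colim_J\op{Fl}_J$ be acyclic, which is seen as for the
topological buildings of \cite{mitchell}. Let $J(w)$ be the right descent set
of $w$. The homology of $\op{Fl}_J$ has a basis of Schubert classes indexed by
the $w$ with $J\cap J(w)=\emptyset$, and a projection maps each of them to the
class with the same index or to zero. In the spectral sequence of the colimit,
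$w$ therefore contributes the homology of the alcove relative to the union of
its facets of types in $J(w)$. For $w\neq1$ the set $J(w)$ is non-empty and
spherical, so these facets have a common point and their union is
contractible.
\end{proof}

\section{A Lefschetz theorem for graphs of Frobenius}\label{sec:lef}

\begin{theorem}\label{thm:lef}
Let $X$ be a smooth separated variety over $k$ and $Y\subset X$ an affine open
subset. Let $p_1:M\to Y$ be projective and $p_2:M\to X$ smooth of relative
dimension $d$. Let $D\subset M$ be a divisor with strict normal crossings
relative to $p_2$, such that $M^\circ=M\setminus D$ is affine. Put
$$
Z=Z_q=\{z\in M\mid p_2(z)=F_q(p_1(z))\}.
$$
Then for large $q$ we have $\HH^i(Z,Z\cap D;\Lambda)=0$ for all $i<d$.
\end{theorem}

Since $dF=0$, the scheme $Z$ is smooth of dimension $d$ and transversal to all
strata of $D$. Let $j:Z\setminus D\to Z$ be the inclusion and
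$\cF=Rj_*\Lambda$. By Poincar\'e duality, the assertion is that
\begin{equation}\label{eq:goal}
\HH^i_c(Z,\cF)=0\quad\text{for }i>d.
\end{equation}
For proper $Z$ this is Artin's vanishing theorem. In general we divide the
analytification of $Z$ into a part where Artin vanishing applies and a part
which, for large $q$, lies in a thin tube around $D$.

\subsection{Recollection on analytic spaces}

We work with Berkovich spaces over the completed algebraic closure of
$k((\tau))$, where $|\tau|=1/2$. A \emph{point} has values in some complete
algebraically closed extension $L$ of this field, and neighbourhoods of the
point are taken over $L$. From \cite[\S\S5--7]{berk} we use the comparison
with algebraic \'etale cohomology, the computation of the stalks of $Rf_!$ on
geometric fibres, the projection formula, and the trace map and Poincar\'e
duality for smooth morphisms. We also use that an affinoid defined over
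$k((\tau))$ has no geometric $\Lambda$-cohomology above its dimension
\cite{hansen}.

A \emph{constant} is a positive integer independent of $q$, of $L$ and of the
point considered. The letter $c$ denotes constants which may change from one
occurrence to the next. All charts and coordinates are chosen before $q$, and
$\FF_q$ is assumed to contain their field of definition.

On an affine $k$-variety $V$ with coordinates $x_i$, define the distance by
$\max_i|x_i(v)-x_i(v')|$ and the \emph{size} by
$\|v\|_V=\max(2,\max_i|x_i(v)|)$. On an arbitrary variety, fix a finite affine
cover and let $\|v\|_V$ be the least size of $v$ in a chart containing it. We
need the following standard estimates.
\begin{enumerate}
\item[(S1)] For a morphism $f$ we have $\|f(v)\|\leq\|v\|^c$. If $f$ is
projective, also $\|v\|\leq\|f(v)\|^c$. In particular, for open subsets
$V_1,V_2$ of a separated variety, $\|v\|_{V_1\cap V_2}$ and
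$\|v\|_{V_1}\|v\|_{V_2}$ are bounded by constant powers of each other.
\item[(S2)] On the unit ball around $v$, a morphism of affine varieties
multiplies distances by at most $\|v\|^c$.
\item[(S3)] Let $f$ be an \'etale morphism of affine varieties and
$\rho\leq\|v\|^{-c}$. Then $f$ maps an open neighbourhood of $v$
isomorphically onto the open ball of radius $\rho$ around $f(v)$. This
neighbourhood lies between the balls of radii $\rho\|v\|^{-c}$ and
$\rho\|v\|^c$ around $v$.
\end{enumerate}
For (S1), use that if functions $g_a$ generate the unit ideal, then some
$|g_a(v)|$ is at least $\|v\|^{-c}$, and that sizes on $\mathbb{P}^n$ are
bounded. Statement (S2) is the Taylor expansion. For (S3), present $f$ by $n$
equations in $n$ variables with invertible Jacobian and apply Hensel's lemma.

For $z\in M$ put $\lambda(z)=\|p_1(z)\|_Y$. For $z\in D$ put
$\|z\|_{M^\circ}=\infty$.

\subsection{The region away from the divisor}

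\begin{lemma}\label{lem:region}
There is a constant $c_0$ such that for every $q$ there is a closed subset
$V\subset Z^\an$, disjoint from $D$, with the following properties:
\begin{enumerate}
\item $\HH^i_c(V,\Lambda)=0$ for $i>d$;
\item $\lambda(z)^q\leq\|z\|_{M^\circ}^{c_0}$ for all $z\in Z^\an\setminus V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M'=p_2^{-1}(Y)$, so that $Z\subset M'$. Let $g_1,\dots,g_n$ generate the
ideal of $M^\circ\setminus M'$ in $M^\circ$, and put $|g|=\max_a|g_a|$. The
sets $\{g_a\neq0\}$ cover $M^\circ\cap M'$, so on this intersection (S1) gives
\begin{equation}\label{eq:loj}
|g(z)|^{-1}\leq(\|z\|_{M^\circ}\|z\|_{M'})^{c_1},\qquad
\|z\|_{M'}\leq\big(\|z\|_{M^\circ}\max(1,|g(z)|^{-1})\big)^{c_1}
\end{equation}
for a constant $c_1$. Put $m=c_1+1$. Let $f$ be the map from $M^\circ\cap M'$
to affine space whose components are the products of some $g_a$ with a
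monomial of degree $\leq m$ in the coordinates of $M^\circ$. It is an
immersion, and
$$
2^{-m}|g(z)|\,\|z\|^m_{M^\circ}\leq|f(z)|\leq|g(z)|\,\|z\|_{M^\circ}^m.
$$
Define $V=\{z\in(Z\setminus D)^\an:|f(z)|\leq2^q\}$. On $V$, the first
inequality of \eqref{eq:loj} gives
$\|z\|_{M^\circ}\leq2^{q+m}\|z\|_{M'}^{c_1}$. The right side is locally
bounded on $Z^\an$. So $V$ does not accumulate at $D$, and is closed.

(1) The set $f(Z\setminus D)$ is the difference of two closed subvarieties of
affine space, of dimensions $\leq d$ and $\leq d-1$. Intersecting them with
the closed polydisc of radius $2^q$, we get $V=V_1\setminus V_2$ with affinoids
$V_2\subset V_1$ satisfying the same dimension bounds. Now use the exact
sequence $\HH^{i-1}(V_2)\to\HH^i_c(V)\to\HH^i(V_1)$.

(2) Let $z\notin V\cup D$. Then $2^q<|f(z)|\leq\|z\|^c_{M^\circ}$. Moreover
$|g(z)|^{-1}\leq\|z\|_{M^\circ}^m$, so \eqref{eq:loj} gives
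$\|z\|_{M'}\leq\|z\|_{M^\circ}^c$, and hence
$\|p_2(z)\|_Y\leq\|z\|_{M^\circ}^c$. The claim follows because the coordinates
of $p_2(z)$ are the $q$-th powers of those of $p_1(z)$.
\end{proof}

\subsection{Local structure}

Embed $M$ as a closed subvariety of $Y\times\mathbb{P}^n$. Let $\delta$ be the
maximum of the distance on $Y$ and the chordal distance on $\mathbb{P}^n$. It
is an ultrametric on points and a continuous function on $(M\times M)^\an$.
For $z\in Z(L)$ and an integer $a\geq1$ put
$$
B_a(z)=\{z'\in Z_L^\an\mid\delta(z,z')<\lambda(z)^{-a}\}.
$$
The point of the next lemma is that its constant does not depend on $q$.

\begin{lemma}\label{lem:disc}
There is a constant $b$ such that for all $q$, all $z\in Z(L)$ and all
$a\geq b$ there is an open set $\Pi$ with
$B_{a+b}(z)\subset\Pi\subset B_a(z)$ and the following properties:
\begin{enumerate}
\item $\Pi$ is isomorphic to an open polydisc, in which $\Pi\cap D$ is a union
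of coordinate hyperplanes;
\item $\Pi\cap D\neq\emptyset$ if $\|z\|_{M^\circ}>\lambda(z)^{ab}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $M$ by finitely many affine open sets $M_\alpha$ equipped with the
following data: an affine open $X_\alpha\subset X$ containing
$p_2(M_\alpha)$, an \'etale map $u:X_\alpha\to\mathbb{A}^{\dim X}$, and a map
$t:M_\alpha\to\mathbb{A}^d$ such that $(up_2,t)$ is \'etale and
$D\cap M_\alpha=\{t_1\cdots t_e=0\}$.

Write $\lambda=\lambda(z)$ and $y=p_1(z)$. As $p_1$ is projective, there is a
chart with $\|z\|_{M_\alpha}\leq\lambda^c$. Apply (S1) and (S3) to the
intersection of $M_\alpha$ with a standard chart of $Y\times\mathbb{P}^n$ in
which $z$ has size $\lambda$. This shows that, for radii below $\lambda^{-c}$,
the balls around $z$ for $\delta$ and for $M_\alpha$ agree up to changing the
radius by a factor $\lambda^c$. For $\rho\leq\lambda^{-c}$, (S3) gives a
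neighbourhood $\widetilde{\Pi}$ of $z$ in $M_L^\an$ which $(up_2,t)$ identifies
with an open polydisc of radius $\rho$. It lies between the $\delta$-balls of
radii $\rho\lambda^{-c}$ and $\rho\lambda^c$.

(1) Since $F(y)=p_2(z)\in X_\alpha$, we have $y\in X_\alpha$ and
$\|y\|_{X_\alpha}\leq\|F(y)\|_{X_\alpha}\leq\lambda^c$. Thus $y$ has size at
most $\lambda^c$ in $Y\cap X_\alpha$. By (S2) and (S3), for
$\rho\le\lambda^{-c}$ the set $p_1(\widetilde\Pi)$ lies in $X_\alpha$, within
distance $\rho\lambda^c$ of $y$. So $Fp_1(\widetilde\Pi)$ and
$p_2(\widetilde\Pi)$ both lie in a neighbourhood of $F(y)$ on which $u$ is an
open immersion. In the coordinates $v=up_2-u(p_2(z))$ and $t$, the subspace
$\Pi=\widetilde\Pi\cap Z_L^\an$ is therefore defined by
$$
v=\psi(v,t),\qquad\psi=(up_1-u(y))^q,
$$
with the power taken componentwise. For $\rho$ below a constant power of
$\lambda^{-1}$, and for every $q\geq2$, we have
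$$
|\psi|\leq(\rho\lambda^c)^q\leq(\rho\lambda^c)^2\leq\rho/2.
$$
Hence $(v,t)\mapsto(v-\psi,t)$ is an automorphism of $\widetilde\Pi$, and $t$
identifies $\Pi$ with the open polydisc of radius $\rho$ around $t(z)$. The
divisor $\Pi\cap D$ is the union of the hyperplanes $t_i=0$ with $i\leq e$ and
$|t_i(z)|<\rho$.

(2) If there is no such $i$, then
$\|z\|_{M^\circ}\leq(\lambda/\rho)^c$ by (S1). It remains to take
$\rho=\lambda^{-a-c}$ and $b$ sufficiently large.
\end{proof}

For such a $\Pi$, the trace $R\Gamma_c(\Pi,\Lambda)[2d]\to\Lambda$ is an
isomorphism. Moreover,
\begin{equation}\label{eq:disc}
R\Gamma_c(\Pi,\cF)=0\quad\text{if }\Pi\cap D\neq\emptyset.
\end{equation}
Indeed, the dual complex is $R\Gamma(\Pi,\Pi\cap D)$, and $\Pi$ and all
intersections of the hyperplanes are acyclic.

\subsection{The tube around the divisor}

\begin{proof}[Proof of Theorem~\ref{thm:lef}]
(1) Put $n=3d+2$ and $a_i=(2n+1-i)b$ for $0\leq i\leq2n$. Assume
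$q>c_0a_0b$, and let $T=Z^\an\setminus V$. By Lemmas~\ref{lem:region}
and~\ref{lem:disc}, the ball $B_{a_0}(z)$ meets $D$ for every point $z$ of $T$.
There is an exact sequence
$$
\HH^i_c(T,\cF)\to\HH^i_c(Z^\an,\cF)\to\HH^i_c(V,\Lambda).
$$
To prove \eqref{eq:goal}, it suffices to show that the first map is zero.

We use twice the following consequence of the truncation triangles. If
complexes $K_0,\dots,K_n$ have their cohomology sheaves in a common range of
$n$ consecutive degrees, and maps $K_i\to K_{i+1}$ vanish on cohomology
sheaves, then $K_0\to K_n$ is zero in the derived category.

Consider the increasing open subsets
$$
R_i=\{(z,z')\mid\delta(z,z')<\lambda(z)^{-a_i}\}\subset(Z\times Z)^\an.
$$
They are equivalence relations, since $\lambda(z)=\lambda(z')$ on $R_i$. Both
projections $\op{pr}_1,\op{pr}_2:R_i\to Z^\an$ are smooth, and their geometric
fibres are the balls $B_{a_i}(z)$.

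(2) Let $K_i$ be the cone of the trace
$R\op{pr}_{2!}\Lambda_{R_i}[2d]\to\Lambda$. Its cohomology lies in degrees
$[-2d-1,0]$. On each stalk, $K_i\to K_{i+1}$ factors through the corresponding
cone for a polydisc $\Pi$, which is zero. So $K_0\to K_n$ vanishes. Then
$\Lambda\to K_n$ vanishes as well, and the trace for $R_n$ has a section. By
the projection formula, the trace
$$
\HH_c^{i+2d}(R_n\cap\op{pr}_2^{-1}T,\op{pr}_2^*\cF)\to\HH^i_c(T,\cF)
$$
is surjective.

(3) Let $T'=\op{pr}_1(R_n\cap\op{pr}_2^{-1}T)$, an open subset of $Z^\an$. For
a point $z$ of $T'$, the ball $B_{a_n}(z)$ is, after extending $L$, a ball
around a point of $T$. So it meets $D$. For $n\leq i\leq2n$ consider the
complexes
$$
K_i'=\big(R\op{pr}_{1!}(\op{pr}_2^*\cF|_{R_i})\big)|_{T'},
$$
whose cohomology lies in degrees $[0,3d]$. On each stalk, $K'_i\to K'_{i+1}$
factors through $R\Gamma_c(\Pi,\cF)$ for a polydisc meeting $D$, and is zero by
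\eqref{eq:disc}. So $K_n'\to K'_{2n}$ vanishes. Since
$R_n\cap\op{pr}_2^{-1}T\subset R_n\cap\op{pr}_1^{-1}T'$, it follows that
$$
\HH_c^{i+2d}(R_n\cap\op{pr}_2^{-1}T,\op{pr}_2^*\cF)\to
\HH_c^{i+2d}(R_{2n},\op{pr}_2^*\cF)
$$
is zero. Composing with the trace for $\op{pr}_2:R_{2n}\to Z^\an$ and using
(2), we find that $\HH^i_c(T,\cF)\to\HH^i_c(Z^\an,\cF)$ is zero.
\end{proof}

\section{Shtukas with poles at the punctures}\label{sec:sht}

\begin{definition}
For $J\subset\Sigma$, let $\cZ_q(J)$ be the stack of pairs
$(\mathcal{E},\varphi)$, where $\mathcal{E}\in\cB$ and
$\varphi:\pi_J(\mathcal{E})\to\pi_J(F\mathcal{E})$ is an isomorphism in
$\cB_J$. Define $\cZ_q(J)\to\cZ_{q^m}(J)$ by
$\varphi\mapsto F^{m-1}(\varphi)\circ\dots\circ F(\varphi)\circ\varphi$, and
put
$$
\cZ(J)=\colim_q\cZ_q(J).
$$
These are prestacks over $\cB$, functorial in $J$.
\end{definition}

A point of $\cZ_q(\Sigma)$ is thus a point $\mathcal{E}$ of $\cB$ with an
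isomorphism $\mathcal{E}|_C\cong F\mathcal{E}|_C$. Such an isomorphism has a
relative position $w\in W$ at the punctures, and $\cZ_q(J)$ is the closed locus
where $w\in W_J$. The Bruhat order defines closed substacks
$\cZ_q(<w)\subset\cZ_q(\leq w)$. A subscript $\cU$ denotes the preimage of an
open substack $\cU\subset\cB$.

The Frobenius fixed point stack of an algebraic stack locally of finite type
is its discrete groupoid of $\FF_q$-points \cite[Lemma 3.3]{var:fb}. Therefore
\begin{equation}\label{eq:sph}
\cZ(J)=\cB\times_{\cB_J}\cB_J(k)\quad\text{if $J$ is spherical.}
\end{equation}

\subsection{Non-spherical types}

\begin{proposition}\label{prop:nonsph}
If $J$ is not spherical, then $\CC(\cB)\simeq\CC(\cZ(J))$.
\end{proposition}

\begin{proof}
We have $\cB_J=B\cG_J$. So $\cZ(J)\to\cB$ is \'etale locally a projection with
fibre $\Phi=\colim_q\cG_J$, where the transition maps are
$$
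\nu_m(\gamma)=F^{m-1}(\gamma)\cdots F(\gamma)\gamma.
$$
By Lemmas~\ref{lem:acyclic} and~\ref{lem:conn}, it suffices to show that every
homology class of $\cG_J$ of degree $i>0$ is killed by some $\nu_m$. Here
homology is the colimit of the duals of the cohomology groups of the finite
type closed subschemes $V\subset\cG_J$ defined over $\FF_q$.

Frobenius acts on the finite group $\HH_\bullet(V)$ by an automorphism. Choose
$a$ such that $F^a$ acts trivially. Since
$$
\nu_{ab}(\gamma)=\nu_a(F^{a(b-1)}\gamma)\cdots\nu_a(F^a\gamma)\,\nu_a(\gamma),
$$
the map $(\nu_{ab})_*$ is the $b$-th power of $(\nu_a)_*$ in the convolution
algebra $\op{Hom}(\HH_\bullet(V),\HH_\bullet(\cG_J))$. Write
$(\nu_a)_*=1+\eta$ in this algebra. As $\cG_J$ is connected, $\eta$ vanishes
in degree $0$, so $\eta^b$ vanishes in degrees $<b$. If $b>i$ is a power of
$\ell$, then $(1+\eta)^b=1+\eta^b$ vanishes in degree $i$.
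\end{proof}

\subsection{Cohomology of the strata}

\begin{proposition}\label{prop:strata}
Let $\cU\subset\cB$ be a quasi-compact open substack and $m$ an integer. For
large $q$ and all $w\in W$ we have
$$
\CC(\cZ_q(\leq w)_\cU,\cZ_q(<w)_\cU)\geq\min(|w|,m).
$$
\end{proposition}

\begin{proof}
(1) Let $w=\sigma_1\cdots\sigma_d$ be a reduced expression. Consider the stack
of galleries
$$
\mathcal{M}=\cB\times_{\cB_{\{\sigma_1\}}}\cB\times\dots
\times_{\cB_{\{\sigma_d\}}}\cB,
$$
with first and last projections $p_1,p_2$. Let $D\subset\mathcal{M}$ be the
union of the $d$ diagonal divisors where two consecutive terms agree. Each of
$p_1,p_2$ is an iterated $\mathbb{P}^1$-bundle, relative to which $D$ has strict
normal crossings and $\mathcal{M}\setminus D$ is affine. The stack
$\{p_2\cong Fp_1\}$ maps properly to $\cZ_q(\leq w)$. The preimage of
$\cZ_q(<w)$ is given by $D$, and the map is an isomorphism elsewhere. So we may
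compute the relative cohomology on this stack.

Fix $P_0\in C(k)$. Adding a trivialization along a multiple $\nu P_0$ gives a
torsor $\cB_\nu\to\cB$ under a connected group $G_\nu$, and likewise
$\mathcal{M}_\nu\to\mathcal{M}$. For large $\nu$, the preimage $\cU_\nu$ of
$\cU$ is a smooth quasi-projective scheme \cite[Lemma 3.1]{var:fb}. By Lang's
theorem, the scheme
$$
Z=\{z\in p_1^{-1}(\cU_\nu)\cap p_2^{-1}(\cU_\nu)\mid p_2(z)=Fp_1(z)\}
$$
is a $G_\nu(\FF_q)$-torsor over $\{p_2\cong Fp_1\}_\cU$. By the
Hochschild--Serre spectral sequence, it suffices to bound $\CC(Z,Z\cap D)$ for
some choice of $\nu$.

(2) We first give a crude bound valid for all $q$ and $w$. Fix $\nu$ and let
$n=\dim\cU_\nu$. Let $j:\mathcal{M}_\nu\setminus D\to\mathcal{M}_\nu$ be the
inclusion. For $y\in\cU_\nu(k)$, let $\Lambda_y$ be the extension by zero to
$\cB_\nu$ of the constant sheaf on $y$. As $D$ has normal crossings relative to
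$p_1$, we have
$Rj_*\Lambda\otimes p_1^*\Lambda_y\cong Rj_*j^*p_1^*\Lambda_y$. Hence, over
$\cU_\nu$,
$$
Rp_{2*}(Rj_*\Lambda\otimes p_1^*\Lambda_y)\cong R(p_2j)_*\,j^*p_1^*\Lambda_y.
$$
The map $p_2j$ is affine and $p_1^*\Lambda_y$ has support of dimension
$\leq d$. By Artin's theorem \cite[XIV.3.1]{sga4}, the complex lies in degrees
$\leq d$. By proper base change, its stalk at $F(y)$ is the compactly supported
cohomology of the fibre of $p_1:Z\to\cU_\nu$ over $y$, with coefficients in
$Rj_*\Lambda$. Thus $\HH^i_c(Z,Rj_*\Lambda)=0$ for $i>d+2n$. Since $Z$ is smooth
of dimension $d$ and transversal to $D$, duality gives
$\CC(Z,Z\cap D)\geq d-2n$.

(3) This leaves the finitely many $w$ with $|w|<m+2n$. For each of them choose
a quasi-compact open $\cU'$ containing $p_2(p_1^{-1}\cU)$, and increase $\nu$ so
that $X=\cU'_\nu$ is a quasi-projective scheme. Take a finite affine open cover
of $\cU_\nu$. Theorem~\ref{thm:lef} applies to each intersection $Y$ of its
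members, with $M=p_1^{-1}(Y)$. The \v{C}ech spectral sequence then gives
$\CC(Z,Z\cap D)\geq d$ for large $q$.
\end{proof}

\begin{corollary}\label{cor:cube}
For $J_0\subset\Sigma$, the total fibre of the cube
$(\CC(\cZ(J)))_{J_0\subset J\subset\Sigma}$ is $\geq|\Sigma\setminus J_0|$.
\end{corollary}

\begin{proof}
We have $\cZ_q(J)\cap\cZ_q(J')=\cZ_q(J\cap J')$. By Mayer--Vietoris for closed
subsets, the total fibre of the cube $\CC(\cZ_q(J)_\cU)$ is
$$
\CC\Big(\cZ_q(\Sigma)_\cU,\bigcup_{\sigma\notin J_0}
\cZ_q(\Sigma\setminus\{\sigma\})_\cU\Big).
$$
The strata outside the union have $\op{supp}w\supset\Sigma\setminus J_0$, and so
$|w|\geq|\Sigma\setminus J_0|$. Filtering by length and applying
Proposition~\ref{prop:strata} with $m=|\Sigma|$ gives the bound for large $q$.
Now take the homotopy limit, first over $q$ and then over $\cU$.
\end{proof}

\section{Cohomology below the dimension of the building}\label{sec:compare}

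The following statement is equivalent to Theorem~\ref{thm:main}(1).

\begin{theorem}\label{thm:compare}
The cone of $\CC(B\cG)\to\CC(B\Gamma)$ is $\geq rs$.
\end{theorem}

\begin{proof}
For $J\subset\Sigma$, let $E(J)$ be the cone of $\CC(\cB)\to\CC(\cZ(J))$. For
spherical $J$, let $Q(J)$ be the cone of $\CC(\cB_J)\to\CC(\cB_J(k))$. For
spherical $J_0$ put
$$
E_{J_0}=\holim_{J\supset J_0\text{ spherical}}E(J),\qquad
Q_{J_0}=\holim_{J\supset J_0\text{ spherical}}Q(J).
$$
We show that $Q_{J_0}\geq rs-|J_0|$. By Lemma~\ref{lem:building}, the case
$J_0=\emptyset$ is the theorem.

(1) We first prove $E_{J_0}\geq rs-|J_0|$. A constant cube has trivial total
fibre. So by Corollary~\ref{cor:cube}, the total fibre of
$(E(J))_{J\supset J_0}$ is $\geq(r+1)s-|J_0|$. It can be formed one puncture at
a time: at $P_i$, take the fibre of the map from the term with
$J\cap\Sigma_i=\Sigma_i$ to the homotopy limit of the other terms. The first
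term is zero by Proposition~\ref{prop:nonsph}. Hence the total fibre is
$E_{J_0}[-s]$, which gives the claim.

(2) Let $J$ be spherical. By \eqref{eq:sph} and proper base change, $E(J)$ is
the cone of
$$
R\Gamma(\cB_J,R\pi_{J*}\Lambda)\to R\Gamma(\cB_J(k),R\pi_{J*}\Lambda).
$$
As $\mathcal{P}_J$ is connected, the cohomology sheaves of $R\pi_{J*}\Lambda$
are constant. They have a basis dual to the Schubert classes, with one element
of degree $2|w|$ for each $w\in W_J$. Restriction to $J'\subset J$ preserves
this element if $w\in W_{J'}$ and kills it otherwise. Truncation therefore
gives a finite filtration of the diagram $E$, whose graded pieces are sums of
diagrams indexed by $w$. The diagram for $w$ has value $Q(J)[-2|w|]$ if
$J\supset\op{supp}w$, and value zero otherwise. It is the right Kan extension
of its restriction to the sets $J\supset\op{supp}w$. Hence $E_{J_0}$ has a
finite filtration whose associated graded is
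$$
\bigoplus_{w:\ J_0\cup\op{supp}w\text{ spherical}}
Q_{J_0\cup\op{supp}w}[-2|w|].
$$

(3) We argue by descending induction on $J_0$. The complex $Q_{J_0}$ is
bounded below. Suppose that its lowest non-zero cohomology lies in a degree
$m<rs-|J_0|$. We claim that every summand with $w\neq1$ is $\geq m+2$. This is
clear if $\op{supp}w\subset J_0$. Otherwise the induction hypothesis gives the
bound $rs-|J_0|-|w|+2|w|\geq m+2$. It follows that
$\HH^m(E_{J_0})\cong\HH^m(Q_{J_0})\neq0$, which contradicts (1).
\end{proof}

\section{The \'etale model and Friedlander's conjecture}\label{sec:fm}

\subsection{Comparison with the complex case}

We use two known results. The first is non-abelian Poincar\'e duality, due to
Gaitsgory and Lurie \cite[\S3.2]{gl}. Let $\mathcal{R}$ be the colimit, over
non-empty finite sets $S$ and surjections, of the Beilinson--Drinfeld
Grassmannians $\op{Gr}_S\to\overline{C}^S$. Over any algebraically closed field
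in which $\ell$ is invertible, $\mathcal{R}\to\op{Bun}_G(\overline{C})$ induces
an isomorphism on $\ZZ_\ell$-homology, and hence on $\Lambda$-cohomology. The
second is Teleman's theorem \cite{teleman}: for a smooth affine complex curve,
the inclusion of $\cG(\mathbb{C})$, with the direct limit topology, into the
group of smooth maps $C(\mathbb{C})\to G(\mathbb{C})$ is a homotopy
equivalence.

Let $O$ be the integral closure of the Witt vectors of $k$ in an algebraic
closure of their fraction field. We identify this algebraic closure with
$\mathbb{C}$. The curve $\overline{C}$ and the points $P_i$ lift to $O$.

\begin{proposition}\label{prop:top}
A lift of $(\overline{C},P_1,\dots,P_s)$ to $O$ gives a ring isomorphism
$$
\HH^\bullet(B\cG,\Lambda)\cong
\HH^\bullet(\op{Map}(C(\mathbb{C}),BG(\mathbb{C})),\Lambda).
$$
It is natural for morphisms of lifted affine curves, and it respects K\"unneth
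components of characteristic classes.
\end{proposition}

\begin{proof}
Call a prestack over $O$ \emph{good} if the restrictions to its fibres over
$k$ and over $\mathbb{C}$ are isomorphisms on $\Lambda$-cohomology. Smooth
proper schemes are good, and colimits and retracts of good prestacks are good.
For a smooth algebraic stack, restriction to the fibre over $\mathbb{C}$ is
always an isomorphism, by local acyclicity.

The map $\op{Gr}_S\to\overline{C}^S$ is ind-proper. Its cohomology sheaves
commute with base change, and are constant of finite rank on each stratum of
the stratification by diagonals. They are thus built from constant sheaves on
the closed diagonals, which are smooth and proper over $O$. So $\op{Gr}_S$ and
$\mathcal{R}$ are good. Since $\op{Bun}_G$ is smooth, the theorem of Gaitsgory
and Lurie, applied to both fibres, shows that $\op{Bun}_G$ is good.

Uniformization holds over $O$ \cite{ds}. So $B\cG$ is, up to sheafification,
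the colimit of the \v{C}ech nerve of $\op{Bun}_G\to B\cG$. The terms of this
nerve are iterated bundles of affine Grassmannians over $\op{Bun}_G$, with
constant cohomology sheaves compatible with base change. Hence they are good,
and so is $B\cG$. By the K\"unneth formula $C\times_OB\cG$ is good, and $BG$ is
good as a retract of $B\cG$. This reduces all assertions to the complex curve.
There they follow from the comparison of \'etale and singular cohomology and
from Teleman's theorem.
\end{proof}

Since $C(\mathbb{C})\simeq\Theta$, this proves Theorem~\ref{thm:main}(2).

\begin{proof}[Proof of Corollary~\ref{cor:sln}]
The evaluation map $\op{Map}(\Theta,B\op{SU}(n))\to B\op{SU}(n)$ has fibre
$\op{SU}(n)^{2g+s-1}$. The odd K\"unneth components of the Chern classes
restrict to the exterior generators of the integral cohomology of the fibre.
By Leray--Hirsch, the integral cohomology of the mapping space is
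torsion-free, and is the tensor product of a polynomial and an exterior
algebra as stated. Theorem~\ref{thm:main} gives the first assertion. For the
second, dualize and take the colimit over the open subsets $C'\subset C$. The
number of punctures tends to infinity, and
$\colim\HH^1(C',\Lambda)=K^\times/(K^\times)^\ell$.
\end{proof}

\subsection{Passage to the algebraic closure}

\begin{proof}[Proof of Theorem~\ref{thm:fm}]
The group $G$ is split, so it is defined over $k\subset\Omega$. The \'etale
cohomology of $BG$ is the same over $k$ and over $\Omega$, and the conjecture
holds over $k$ by \cite{fm}. So we have to show that
\begin{equation}\label{eq:rigid}
\HH_\bullet(G(k),\Lambda)\to\HH_\bullet(G(\Omega),\Lambda)
\end{equation}
is bijective.

(1) Let $G$ be simply connected and almost simple. The field $\Omega$ is the
directed union of the rings $k[C]\subset\Omega$ of smooth affine curves, and
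the number of punctures tends to infinity. By Theorem~\ref{thm:main}(1), the
map \eqref{eq:rigid} is identified with
$\HH_\bullet(BG)\to\colim_C\HH_\bullet(B\cG_C)$. It is injective, because $BG$
is a retract of each $B\cG_C$.

For surjectivity, let $C_0=C$ and let $C_{m+1}\to C_m$ be the maximal
elementary abelian \'etale $\ell$-cover, with function field in $\Omega$. It
suffices to show $\colim_m\HH_\bullet(B\cG_{C_m})=\HH_\bullet(BG)$. The covers
are tame. So the tower lifts to $O$ together with its smooth
compactifications, and the lift is the corresponding tower over $\mathbb{C}$
\cite[XIII]{sga1}. By Proposition~\ref{prop:top} we may work with the mapping
spaces. The fibre of the evaluation
$\op{Map}(C_m(\mathbb{C}),BG(\mathbb{C}))\to BG(\mathbb{C})$, at compatible
base points, is a connected $H$-space with homotopy groups
$\HH^1(C_m(\mathbb{C}),\ZZ)\otimes\pi_iG(\mathbb{C})$. The transition maps on
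$\HH^1$ are divisible by $\ell$. So the colimit of the fibres is a simple
space whose homotopy groups are $\ZZ[1/\ell]$-modules. It is
$\Lambda$-acyclic, and the claim follows.

(2) For a torus $T$, the map \eqref{eq:rigid} is bijective since
$T(\Omega)/T(k)$ is uniquely divisible. Bijectivity passes to products by the
K\"unneth formula. A general $G$ admits a central isogeny $G'\to G$ from a
product of a torus and groups as in (1). The kernel has the same finite group
of points $\mu$ over $k$ and over $\Omega$. Comparing the fibrations
$BG'(-)\to BG(-)\to K(\mu,2)$ for the two fields finishes the proof.
\end{proof}

\section{The parabolic subcomplex and the remaining degrees}\label{sec:par}

Now let $k$ be any algebraically closed field, $A=k[C]$, $K=k(C)$ and
$\Gamma=\SL_2(A)$.

\subsection{Integral coefficients}

By \cite[Section 3]{wendt}, the stabilizer of a cell of $\fX_C$ is $\SL_2(k)$,
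or $V\rtimes k^\times$, or $\{\pm1\}\times V$. Here $V$ is a vector group of
unipotent elements fixing a point of $\mathbb{P}^1(K)$. The cells of $\fP_C$
are those of the first two kinds. A torus $k^\times$ in a stabilizer
corresponds to a decomposition $A^2=\mathcal{L}\oplus\mathcal{L}^{-1}$, and its
fixed set is the apartment of this decomposition. We use that
\begin{equation}\label{eq:suslin}
\HH_\bullet(k^\times,\ZZ)\cong\HH_\bullet(V\rtimes k^\times,\ZZ),
\end{equation}
which also holds modulo $\pm1$, cf.\ \cite[Theorem 4.6.2]{knudson}.

\begin{proof}[Proof of Theorem~\ref{thm:par}]
(1) Let $\mathfrak{A}$ be the apartment of a decomposition
$A^2\cong\mathcal{L}\oplus\mathcal{L}$. The normalizer of its torus is
isomorphic to $N(A)$. The tori in any cell stabilizer are conjugate, so
$N(A)\backslash\mathfrak{A}\to\Gamma\backslash\fP_C(\mathcal{L})$ is bijective
on cells. By \cite[Proposition 5.8]{wendt}, the inclusion of stabilizers is
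$N(k)\subset\SL_2(k)$ for a set of vertex orbits indexed by
$A^\times/(A^\times)^2$, and is $k^\times\subset V\rtimes k^\times$ for all
other cells. By \eqref{eq:suslin}, the isotropy spectral sequence for the cone
of the map of Borel constructions is concentrated in the column of vertices.
Its abutment is therefore the stated sum of relative homology groups. Since
$\mathfrak{A}$ is contractible, this gives the exact sequence.

(2) For $\xi\in\mathbb{P}^1(K)$, let $B_\xi=U_\xi\rtimes T$ be its stabilizer
in $\Gamma$. Here $T\cong A^\times$ is determined by a complement of
$\xi\cap A^2$, with apartment $\mathfrak{A}$. Let $\fS_\xi$ be the union of the
fixed sets of the elements $u\neq1$ of $U_\xi$. Each fixed set is a product of
horoballs centred at $\xi$, and so is any finite intersection of them. By the
nerve lemma, $\fS_\xi$ and $\fS_\xi\cap\mathfrak{A}$ are contractible. A
similar argument is used over finite fields in \cite{ab}.

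A cell of $\fS_\xi\cap\fP_C$ is fixed by a torus in $B_\xi$, so it is
$U_\xi$-conjugate to a cell of $\mathfrak{A}$. That cell is unique, because
$U_\xi$ preserves the $s$ Busemann functions of $\xi$. Hence
$$
T\backslash(\fS_\xi\cap\mathfrak{A})\to B_\xi\backslash(\fS_\xi\cap\fP_C)
$$
is bijective on cells, and the inclusions of stabilizers have the form
$k^\times\subset V\rtimes k^\times$. By \eqref{eq:suslin} and the
Hochschild--Serre spectral sequence,
$$
\HH^{B_\xi}_\bullet(\fS_\xi\cap\fP_C)\cong\HH_\bullet(T)\cong
\HH_\bullet(B_\xi)\cong\HH_\bullet^{B_\xi}(\fS_\xi).
$$

Let $\fS=\fP_C\cup\bigcup_\xi\fS_\xi$. Each cell of $\fS$ outside $\fP_C$ lies
in exactly one $\fS_\xi$. Shapiro's lemma gives
$$
\HH^\Gamma_\bullet(\fS,\fP_C)\cong
\bigoplus_{\xi\in\Gamma\backslash\mathbb{P}^1(K)}
\HH_\bullet^{B_\xi}(\fS_\xi,\fS_\xi\cap\fP_C)=0.
$$
The cells outside $\fS$ have stabilizer $\{\pm1\}$. So, with
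$\ZZ[1/2]$-coefficients,
\begin{equation}\label{eq:free}
\HH^\Gamma_\bullet(\fX_C,\fP_C)\cong
\HH_\bullet(\Gamma\backslash\fX_C,\Gamma\backslash\fS),
\end{equation}
and this vanishes above degree $s$. Both parts of the proof apply to
$\Gamma/\{\pm1\}$, for which \eqref{eq:free} holds integrally.
\end{proof}

\subsection{The middle degree}

\begin{proposition}\label{prop:sharp}
Let $k=\overline{\FF}_p$, let $\ell\neq p$ be odd, and let
$\overline{C}=\mathbb{P}^1$ and $s\geq4$. Then $\HH_s(\Gamma,\ZZ/\ell)$ is
infinite. In particular, the map of Theorem~\ref{thm:main}(1) is not surjective
in degree $s$.
\end{proposition}

\begin{proof}
We have $\op{Pic}(C)=0$. The mod $\ell$ homology of $N(k)$ and of $N(A)$ is
finite in each degree, and so is that of $\SL_2(k)$ by \cite{fm}. The proof of
Theorem~\ref{thm:par}(1) works with any constant coefficients, so
$\HH_{s-1}^\Gamma(\fP_C,\ZZ/\ell)$ is finite. By \eqref{eq:free}, it remains to
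show that the pair $(\Gamma\backslash\fX_C,\Gamma\backslash\fS)$ has infinitely
many independent $s$-cycles mod $\ell$.

The $s$-cells of the quotient are the isomorphism classes in $\cB(k)$, and the
$(s-1)$-cells are those in $\cB_{\{\sigma\}}(k)$ for $\sigma\in\Sigma$. The
trivial bundle with $s$ pairwise distinct $\FF_q$-rational flags gives
$(1+o(1))q^{s-3}$ cells of dimension $s$ outside $\fS$. Their faces outside
$\fS$ are $\FF_q$-points with finite automorphism group in fixed quasi-compact
open subsets of the stacks $\cB_{\{\sigma\}}$. These stacks have dimension
$s-4$, so there are $O(q^{s-4})$ such faces. The dimension of the space of
cycles is therefore unbounded as $q$ grows.
\end{proof}

\end{document}
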